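# The Fourier restriction conjecture over the p-adic numbers in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Fourier restriction conjecture for every nondegenerate paraboloid in $\mathbb Q_p^3$, for every prime $p$. This gives the Hickman–Wright restriction conjecture in $(\mathbb Z/N\mathbb Z)^3$ for all moduli $N$ composed of primes from any fixed finite set. For anisotropic quadratic forms we prove the restriction conjecture and the sharp reverse square function estimate in every dimension in which such forms exist. The proof is self-contained. It combines a majorant built by the polynomial method with an entropy argument on wave packets.

## 1. Introduction

Fix a prime $p$ and the standard character $\chi$ of $\mathbb Q_p$, whose kernel is $\mathbb Z_p$. Let $Q$ be a nondegenerate quadratic form in $d$ variables. Put $n=d+1$ and $q_0=2n/(n-1)$. The restriction conjecture says that the operator

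$$\mathcal Ef(t,x)=\int_{\mathbb Z_p^d}f(\xi)\,\chi\big(x\cdot\xi-tQ(\xi)\big)\,d\xi$$

is bounded from $L^q(\mathbb Z_p^d)$ to $L^q(\mathbb Q_p^n)$ for all $q>q_0$. The function $f=1$ shows that this range cannot be enlarged.

When $Q$ has integral coefficients, the discrete counterpart is

$$\mathcal E_Nf(t,x)=N^{-d}\sum_{\xi\in(\mathbb Z/N)^d}f(\xi)\,e^{2\pi i(x\cdot\xi-tQ(\xi))/N}.$$

Hickman and Wright [HW, §3] conjectured, for $Q=\xi_1^2+\dots+\xi_d^2$ and odd $N$, that

$$\|\mathcal E_Nf\|_{\ell^{q_0}}\le C_\varepsilon N^\varepsilon\|f\|_{L^{q_0}}.\tag{1}$$

On finite sets, $\ell^q$ refers to counting measure and $L^q$ to normalized counting measure.

### Previous results

Hickman and Wright arrived at the Kakeya maximal conjecture over $\mathbb Z/N$ as the geometric consequence of (1). That conjecture was proved by Dhar [Dh], building on [Dv, EOT, DD, Ar].

For restriction itself, [HW] treats $n=2$ and proves the Stein–Tomas estimate in all dimensions. For $n=3$ this gives the exponent $4$, against the conjectured $3$, and I know of no better exponent in print. Some Euclidean partial results can be expected to transfer. In particular, Shen's $p$-adic Furstenberg theorem [Sh] is the kind of input with which Wang–Wu [WW] and Demeter–Wu [DW] reached $22/7$ in $\mathbb R^3$.

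Over $\mathbb R$, restriction for the elliptic paraboloid follows from OpenAI's 2026 proof of the local smoothing conjecture [OA], and the square function estimate in $\mathbb R^3$ is deduced in [SF]. I know of no $p$-adic version of that work, and it is not used here. Note also that for $p\equiv1\pmod 4$ the form $\xi_1^2+\xi_2^2$ is isotropic, so the standard $p$-adic paraboloid is hyperbolic.

### New results

A form is *anisotropic* if it has no nontrivial zero. Over $\mathbb Q_p$ such forms exist exactly when $d\le4$.

**Theorem 1.** *Suppose that $d=2$ or that $Q$ is anisotropic. Then for every $q>q_0$,*
$$\|\mathcal Ef\|_{L^q(\mathbb Q_p^n)}\le C_{p,Q,q}\|f\|_{L^{q_0}(\mathbb Z_p^d)}.$$
*In particular, the restriction conjecture holds for every nondegenerate paraboloid in $\mathbb Q_p^3$.*

**Theorem 2.** *Let $Q$ be as in Theorem 1, with coefficients in $\mathbb Z_p$. Then (1) holds for all $N=p^k$, with $C_\varepsilon$ depending only on $p,Q,\varepsilon$.*

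By the Chinese remainder theorem, $\mathcal E_N$ is a tensor product over the prime powers dividing $N$, up to multiplying $(t,x)$ by units. Norms from $L^{q_0}$ to $\ell^{q_0}$ multiply, by Fubini's theorem. We therefore obtain the following.

**Corollary.** *For $n=3$, the Hickman–Wright estimate (1) holds for every $N$, with a constant depending only on $\varepsilon$ and the set of primes dividing $N$.*

**Theorem 3.** *Let $Q$ be anisotropic with coefficients in $\mathbb Z_p$, and let $N=p^k$. As $\kappa$ ranges over the residue classes modulo $p^{\lfloor k/2\rfloor}$,*
$$\|\mathcal E_Nf\|_{\ell^{q_0}}\le C_{p,Q,\varepsilon}N^\varepsilon\Big\|\Big(\sum_\kappa|\mathcal E_N(f1_\kappa)|^2\Big)^{1/2}\Big\|_{\ell^{q_0}}.$$

Two parts of the Hickman–Wright conjecture are not proved here. Our constants depend on $p$; uniformity in $p$ would include the open prime field restriction problem [MT]. We also do not treat isotropic forms in three or more variables.

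### Outline

To estimate $\sum_E|\mathcal E_Nf|^2$, we embed $E$ in the $p$-power roots of unity, as in [Ar, Dh], and take a low-degree polynomial vanishing on it. Its valuations on polydiscs define a weight on boxes (§2). The key property is that averaging this weight across $m$ consecutive scales costs only a power of $m$, independently of $N$. We can therefore work on a bounded number of scales at a time.

We then lengthen a random wave packet step by step, from a point to a full tube, while tracking an entropy potential (§3). If its frequencies concentrate near a subspace, we use the uncertainty principle (§4) and induction on the dimension of that subspace. If they spread out many times, the position is forced to be equidistributed wherever the time variable is random (§5). Section 6 combines these two cases.

The dichotomy is in the spirit of Bourgain–Guth [BG]. The passage from small entropy increments to translation invariance is in the spirit of Hochman [Ho]. In the hyperbolic case we use rectangular caps, as do Lee and Vargas [Le, Va].

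### Conventions

Logarithms and entropies are to base $p$. We write $H$ for Shannon entropy and $I$ for mutual information. Constants may depend on $p$ and $Q$.

Suppose that $Q$ has coefficients in $\mathbb Z_p$. Then $\mathcal Ef$ is constant on cosets of $\mathbb Z_p^n$. On $p^{-k}\mathbb Z_p^n$ it depends only on the averages of $f$ over cosets of $p^k\mathbb Z_p^d$. Thus Theorem 2 is equivalent to

$$\|\mathcal Ef\|_{L^{q_0}(B(0,R))}\lesssim_\varepsilon R^\varepsilon\|f\|_{L^{q_0}}\qquad(R\ge1).\tag{2}$$

Both (2) and Theorem 1 are unaffected by scaling $Q$ and by linear changes of variable. So we assume from now on that we are in one of two cases:

- **(a)** $Q$ is anisotropic, with coefficients in $\mathbb Z_p$;
- **(h)** $d=2$ and $Q=\xi_1\xi_2$.

Let $A$ be the Hessian of $Q$, so that $Q(\xi+\eta)=Q(\xi)+A\xi\cdot\eta+Q(\eta)$. Put $N=p^k$ with $k\ge1$, $G=(\mathbb Z/N)^n$, and $n'=n/(n-1)=q_0/2$.

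## 2. A majorant from the polynomial method

Let $z\in G$, $v\in(\mathbb Z/N)^d$ and $\lambda=(\lambda_0,\dots,\lambda_d)\in\{0,\dots,k\}^n$. Write $e_1,\dots,e_d$ for the spatial basis vectors. The *box* $B(z,v,\lambda)$ is the coset

$$z+\big\langle p^{\lambda_0}(1,v),\ p^{\lambda_1}e_1,\dots,p^{\lambda_d}e_d\big\rangle\subset G.$$

Points are boxes. A *line* of direction $v$ is a box with $\lambda=(0,k,\dots,k)$. Inequalities between vectors are coordinatewise, and integers are identified with constant vectors.

A *weight* is a nonnegative function $\omega$ on boxes with the following properties. In (W2) and (W3), $\lambda\le\lambda'\le\lambda+m$.

- **(W1)** If $B'\subset B$, then $\omega(B)\le\omega(B')$.
- **(W2)** $\omega(B(z,v,\lambda'))\le p^m\,\omega(B(z,v,\lambda))$.
- **(W3)** The average of $\omega(B(z',v,\lambda'))$ over $z'\in B(z,v,\lambda)$ is at most $(m+1)^n\,\omega(B(z,v,\lambda))$.

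Nonnegative constants are weights. The class of weights is closed under sums, minima, and pullback by translations and by shears $(t,x)\mapsto(t,x+tv)$.

Write $\omega(z)=\omega(\{z\})$. Let $\omega^*(v)$ be the maximum of $\omega$ over lines of direction $v$. A *majorant* of $E\subset G$ is a strictly positive weight with $\omega(z)\ge1$ for all $z\in E$.

**Proposition 2.1.** *Every nonempty $E\subset G$ has a majorant with*
$$\mathbb E_v\,\omega^*(v)+\mathbb E_z\,\omega(z)\lesssim k^{O(1)}|E|^{1/n}/N.$$

*Proof.* We work in $\mathbb C_p$, with $\operatorname{val}(p)=1$. Let $\zeta$ be a primitive $N$th root of unity, and let $D=\lfloor|E|^{1/n}\rfloor$. Since $(D+1)^n>|E|$, there is a nonzero polynomial $F$ in $n$ variables, of degree at most $D$ in each, that vanishes at $\zeta^z=(\zeta^{z_0},\dots,\zeta^{z_d})$ for all $z\in E$. Scale $F$ so that the least valuation of a coefficient is $0$.

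For $0\le i\le k$ put
$$\rho_i=\frac{p^{i+1-k}}{p-1},\qquad D_i=\{y:\operatorname{val}(y-1)\ge\rho_i\}.$$
Each $D_i$ is a multiplicative group. For $i<k$ we have $\operatorname{val}(\zeta^{p^i}-1)=\rho_i$, and the $p$th power map sends $D_i$ into $D_{i+1}$. It is onto, because $\operatorname{val}(y-1)<\rho_i$ implies $\operatorname{val}(y^p-1)=p\operatorname{val}(y-1)<\rho_{i+1}$.

Given a box $B=B(z,v,\lambda)$, let $\Lambda\subset\mathbb Z^n$ be the preimage of $B-z$. Let $D(B)$ be the translate by $\zeta^z$ of the group generated by all $(y^{a_0},\dots,y^{a_d})$ with $y\in D_0$ and $a\in\Lambda$. This set depends only on $B$, and it increases with $B$. Taking $v\in\{0,\dots,N-1\}^d$, we have

$$D(B)=\{\zeta^z\cdot(y_0,\ y_0^{v_1}y_1,\dots,y_0^{v_d}y_d):\ y_i\in D_{\lambda_i}\}.$$

Define $\omega_0(B)=\inf_{D(B)}\operatorname{val}F$. Then (W1) holds. In the coordinates above, write $F=\sum_\alpha c_\alpha\prod_i(y_i-1)^{\alpha_i}$, where $\operatorname{val}c_\alpha\ge0$. By the formula for the Gauss norm, the infimum is attained and

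$$\omega_0(B)=\min_\alpha\Big(\operatorname{val}c_\alpha+\sum_i\alpha_i\rho_{\lambda_i}\Big).\tag{3}$$

This gives (W2).

For (W3), it suffices to increase one coordinate $\lambda_i=l$ by $m$ and to prove the bound with factor $m+1$. Fix the other variables at a point where the infimum is attained. This leaves the value for $B$ unchanged and can only increase the values for its sub-boxes.

We are left with a polynomial in one variable with integral coefficients. It is an integral constant times a product of integral linear factors $c(y-\alpha)$. The minimum valuation on a disc is additive over products, so it suffices to treat one such factor.

If $\alpha\notin D_l$, its valuation is constant on $D_l$. Otherwise its minimum on $D_l$ is $\operatorname{val}c+\rho_l$, and its minimum on the sub-disc $\zeta^{jp^l}D_{l+m}$ is
$$\operatorname{val}c+\min\big(\operatorname{val}(\zeta^{jp^l}-\alpha),\ \rho_{l+m}\big).$$
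For $0\le a<m$, the $j$ with $\operatorname{val}(\zeta^{jp^l}-\alpha)>\rho_{l+a}$ lie in one class modulo $p^{a+1}$. So the average over $j$ is at most

$$\operatorname{val}c+\rho_l+\sum_{a<m}(\rho_{l+a+1}-\rho_{l+a})p^{-a-1}\le(m+1)(\operatorname{val}c+\rho_l).$$

This proves (W3).

For $z\in E$ we have $\omega_0(z)\ge\rho_k>1$. Hence $\omega=\min(\omega_0,1)+1/N$ is a majorant of $E$.

It remains to bound $\omega^*$, which we do by a valuation form of the Schwartz–Zippel lemma, as in [Ar]. Let $\bar F\ne0$ be the reduction of $F$ over $\overline{\mathbb F}_p$, and let $\operatorname{ord}$ denote the order of vanishing at $y=1$. Since $\zeta$ reduces to $1$ and $\rho_0\le2/N$, (3) gives

$$N\omega^*(v)\le1+2\min\big(N,\ \operatorname{ord}\bar F(y,y^{v_1},\dots,y^{v_d})\big).$$

Extend $\operatorname{ord}$ to the algebraic closure of $\overline{\mathbb F}_p((y-1))$. We have $\operatorname{ord}(y^j-y^{j'})=p^{\operatorname{val}(j-j')}$. So the count just made shows that, for every $\alpha$ in this field,
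$$\mathbb E_{0\le j<N}\min\big(N,\max(0,\operatorname{ord}(y^j-\alpha))\big)\le k+1.$$
Fix $v_1,\dots,v_{d-1}$ and factor in the last variable. Averaging over $v_d$ bounds the truncated order by that of the leading coefficient, plus $D(k+1)$. After $d$ such steps we are left with a nonzero polynomial in $y$ of degree at most $D$. Hence $\mathbb E_v\,\omega^*(v)\lesssim kD/N$.

Finally, (W3) and (W1) give $\mathbb E_z\,\omega(z)\le(k+1)^n\omega(G)\le(k+1)^n\,\mathbb E_v\,\omega^*(v)$. ∎

The usual random translation argument, used in this subject in [EOT, Dh], strengthens this bound.

**Corollary 2.2.** *Let $E\subset G$ be nonempty and let $g\ge0$ be a function on $(\mathbb Z/N)^d$. Then $E$ has a majorant with*
$$\mathbb E_v\,g(v)\omega^*(v)\lesssim k^{O(1)}N^{-1}|E|^{1/n}\|g\|_{L^{n'}}.$$
*The same holds for $\mathbb E_z\,g(z)\omega(z)$ when $g\ge0$ is a function on $G$.*

*Proof.* Let $\Omega$ be the domain of $g$, and let $w$ denote $\omega^*$ or $z\mapsto\omega(z)$, as appropriate.

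First suppose that $g=1_U$ with $U$ nonempty. Take $J=\lfloor|\Omega|/|U|\rfloor$ independent random translates $U+h_j$. A given point lies in at least $i$ of them with probability at most $1/i!$. So we can choose them with overlap $O(k)$.

Let $\phi_j$ be the shear, respectively the translation, by $h_j$. Apply Proposition 2.1 to $\bigcup_j\phi_j(E)$. For some $j$,
$$\mathbb E\,[1_{U+h_j}w]\lesssim k^{O(1)}J^{-1}(J|E|)^{1/n}/N.$$
The pullback of this weight by $\phi_j$ is the required majorant.

For general $g$ and $2^i\le|\Omega|$, let $g_i$ be the $2^i$th largest value of $g$. Let $U_i$ consist of the $\min(2^{i+1},|\Omega|)$ points where $g$ is largest. Then $g\le\sum_ig_i1_{U_i}$ and $\|g_i1_{U_i}\|_{L^{n'}}\le2\|g\|_{L^{n'}}$. Take the minimum of the $O(k)$ majorants obtained for the sets $U_i$. ∎

## 3. Wave packets and a weighted inequality

### Cells and mass

In case (a), a *shape* is a constant vector $\theta\in\mathbb Z_{\ge0}^d$, and $\theta^*=\theta$. In case (h), a shape is any $\theta\in\mathbb Z_{\ge0}^2$, and $\theta^*=(\theta_2,\theta_1)$. In both cases $\theta+\theta^*$ is a constant vector, and we denote its value by $[\theta]$. We also put $|\theta|=\sum_i\theta_i$.

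Write $p^\theta$ for the diagonal matrix with entries $p^{\theta_i}$. Congruences modulo $p^\theta$ are coordinatewise. We have
$$Ap^\theta=p^{\theta^*}A,\qquad Q(p^\theta\xi)=p^{[\theta]}Q(\xi).$$
A *cap* of shape $\theta$ is a residue class modulo $p^\theta$.

Let $\sigma\ge0$ be an integer and put $\tau=\sigma+\theta^*$. The *cell of type $(\sigma,\theta)$* through $(t_0,x_0,\xi_0)\in\mathbb Z_p\times\mathbb Z_p^d\times\mathbb Z_p^d$ is the set of $(t,x,\xi)$ with

$$t\equiv t_0\ \ (p^\sigma),\qquad x-x_0\equiv(t-t_0)A\xi_0\ \ (p^\tau),\qquad\xi\equiv\xi_0\ \ (p^\theta).$$

The cells of each type form a partition. The partition is refined when $\sigma$ or $\theta$ increases.

A cell is *admissible* if $\sigma+[\theta]\le k$, or equivalently $\tau+\theta\le k$. It is a *packet of shape $\theta$* if equality holds. Modulo $N$, an admissible cell $C$ is the product of a cap $\kappa$ and the box
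$$\operatorname{box}(C)=B\big((t_0,x_0),A\xi_0,(\sigma,\tau)\big).$$
Here $\xi_0$ may be any point of $\kappa$. We write $\omega(C)=\omega(\operatorname{box}(C))$.

Fix $f\ne0$, and put $u=\mathcal E_Nf$ and $u_\kappa=\mathcal E_N(f1_\kappa)$. The *mass* of $C$ and its mass per unit time are

$$\mu(C)=\sum_{\operatorname{box}(C)}|u_\kappa|^2,\qquad\nu(C)=p^{\sigma-k}\mu(C).$$

**Lemma 3.1.**

1. *If $\tau+\theta\le k$, the functions $u_\kappa(t,\cdot)$, for caps $\kappa$ of shape $\theta$, are orthogonal on each residue class modulo $p^\tau$.*
2. *If $C$ is admissible with cap $\kappa$, then the sum of $|u_\kappa|^2$ over each nonempty time slice of $\operatorname{box}(C)$ equals $\nu(C)$.*

*Proof.* On summing over $x\equiv x_0\ (p^\tau)$, two frequencies $\xi$ and $\xi+\eta$ interact only if $\eta\equiv0\ (p^{k-\tau})$. This proves part 1.

For part 2, the phase of such a term is $x_0\cdot\eta-t(A\xi\cdot\eta+Q(\eta))$. Replacing $(t,x_0)$ by $(t+h,x_0+hA\xi_0)$ with $p^\sigma\mid h$ changes it by
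$$hA(\xi_0-\xi)\cdot\eta-hQ(\eta).$$
The first term vanishes modulo $N$, since $hA(\xi_0-\xi)\equiv0\ (p^\tau)$. For the second, write $k-\tau=\theta+j$ with $j=k-\sigma-[\theta]\ge0$. Then $hQ(\eta)$ is divisible by $p^{\sigma+[\theta]+2j}$, and hence by $N$. ∎

### The weighted inequality

**Theorem 3.2.** *For every $\varepsilon>0$ there is $M=M(p,Q,\varepsilon)$ with the following property. For all $k$, $f$ and strictly positive weights $\omega$, there is a shape $\theta$ with $0\le k-[\theta]<2M$ such that*
$$\sum_{z\in G}|u(z)|^2\omega(z)\le N^\varepsilon\sum_{T\text{ packet of shape }\theta}\mu(T)\omega(T).$$

*Proof of Theorems 2 and 3, assuming Theorem 3.2.* These packets have $\sigma<2M$. So (W1) and (W2) give $\omega(T)\le p^{2M}\omega^*(A\xi)$ for every $\xi$ in the cap of $T$. By Plancherel's theorem,
$$\sum_T\mu(T)\omega(T)\le p^{2M}N\,\mathbb E_\xi|f(\xi)|^2\omega^*(A\xi).$$
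The map $\xi\mapsto A\xi$ has fibres of bounded size. Apply Corollary 2.2 with $g(v)=\sum_{A\xi=v}|f(\xi)|^2$. For every $E\subset G$ we get
$$\sum_E|u|^2\lesssim_\varepsilon N^{2\varepsilon}|E|^{1/n}\|f\|_{L^{q_0}}^2.$$
Thus the $j$th largest value of $|u|^2$ is $\lesssim_\varepsilon N^{2\varepsilon}j^{-1/n'}\|f\|_{L^{q_0}}^2$. Summing the $n'$th powers proves Theorem 2.

For Theorem 3, let $g=\sum_\kappa|u_\kappa|^2$, summed over caps of shape $\lfloor k/2\rfloor$. In case (a), each cap of shape $\theta$ is a union of at most $p^{dM}$ of these caps. By Cauchy–Schwarz and (W1),
$$\sum_T\mu(T)\omega(T)\le p^{dM}\sum_zg(z)\omega(z).$$
Corollary 2.2 now gives $\sum_E|u|^2\lesssim_\varepsilon N^{2\varepsilon}|E|^{1/n}\|g\|_{\ell^{n'}}$, and we conclude in the same way. ∎

### The potential

Fix a strictly positive weight $\omega$. All random variables below take finitely many values. For a random admissible cell $C$ with $\mu(C)>0$, and a random variable $Y$, put

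$$\Psi(C\mid Y)=\mathbb E\log\big(\mu(C)\omega(C)\big)+H(C\mid Y).$$

We omit $Y$ when it is constant. Thus $\Psi(C\mid Y)$ is the average of $\Psi$ over the conditional laws of $C$. Conditioning on a further variable $Y'$ lowers $\Psi$ by an amount between $0$ and $H(Y')$.

We will repeatedly use Gibbs' inequality:

$$\mathbb E\log g(X)+H(X)\le\log\sum_xg(x).\tag{4}$$

Equality holds when the law of $X$ is proportional to $g$.

**Lemma 3.3 (dilation).** *Let $C$ be a random admissible cell of type $(\sigma,\theta)$, and let $C^-\supset C$ have type $(\sigma-m,\theta)$. Then $\Psi(C)\le\Psi(C^-)+m$.*

*Proof.* By (W2), $\sum_{C\subset C^-}\mu(C)\omega(C)\le p^m\mu(C^-)\omega(C^-)$. Apply (4) conditionally on $C^-$. ∎

**Lemma 3.4 (lengthening).** *Let $C$ be a random cell of type $(\sigma,\theta)$, where $\sigma+[\theta]=k-M$ and $\sigma\ge M\ge0$. There is a random packet $T'$ of shape $\theta+M$, whose cap lies in that of $C$ and whose box contains that of $C$, such that*
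$$\nu(T')\ge\tfrac12p^{-dM}\nu(C),\qquad\Psi(C)\le\Psi(T')+1+n\log(M+1).$$

*Proof.* There is one candidate $T'$ for each of the $p^{dM}$ subcaps. Each candidate has time parameter $\sigma-M$ and the same $\tau$ as $C$. By Lemma 3.1, $\sum\nu(T')=\nu(C)$.

Discard the candidates with $\nu(T')<\frac12p^{-dM}\nu(C)$, and choose among the rest with probability proportional to $\nu(T')$. Each probability is at most $2\nu(T')/\nu(C)$. Hence
$$H(T'\mid C)\ge\mathbb E\log\frac{\nu(C)}{\nu(T')}-1=\mathbb E\log\frac{\mu(C)}{\mu(T')}+M-1.$$
Since $H(C)-H(T')=H(C\mid T')-H(T'\mid C)$, we get
$$\Psi(C)-\Psi(T')\le1-M+\mathbb E\log\frac{\omega(C)}{\omega(T')}+H(C\mid T').$$
Given $T'$, the cell $C$ is determined by one of the $p^M$ time segments of $\operatorname{box}(T')$. Now apply (4) and (W3). ∎

Dilating a packet by $M$ and then lengthening it produces a new packet. Lengthening costs only $O(\log M)$. Our task is to replace the cost $M$ of dilation by $o(M)$.

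## 4. Flat packets

Let $T$ be a packet of shape $\theta$, with parameters $\sigma,\tau$ and $\nu(T)>0$. Let $h$ be a shape with $[h]\le\sigma$. For each subcap of shape $\theta+h$, there is exactly one packet $T'$ with that cap whose box contains $\operatorname{box}(T)$. We call it an *extension* of $T$. Its parameters are $\sigma-[h]$ and $\tau-h$. We say that $T'$ is *$\eta$-heavy* if $\nu(T')\ge\eta\nu(T)$.

An extension of an extension is an extension, and the heaviness constants multiply. By Lemma 3.1, $\sum_{T'}\nu(T')\ge\nu(T)$. Therefore

$$T\text{ has a }p^{-|h|}\text{-heavy extension of shape }\theta+h.\tag{5}$$

Suppose that $\sigma\ge2M$. Write the points of the cap of $T$ as $\xi_0+p^\theta b$. The extensions of shape $\theta+M$ are then indexed by $b\in(\mathbb Z/p^M)^d$. Let $\Xi_{M,\eta}(T)$ be the set of indices of the $\eta$-heavy ones.

By a *subspace* we mean a direct summand $W$ of $\mathbb Z_p^d$. We write $W^\perp$ for its annihilator under the dot product. The packet $T$ is *$(M,\eta)$-flat along $W$* if all differences of elements of $\Xi_{M,\eta}(T)$ lie in $W$ modulo $p^M$. This condition becomes stronger as $\eta$ decreases.

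**Lemma 4.1 (flatness is inherited).** *Let $T$ be $(M,\eta)$-flat along $W$, and let $T_1$ be an $\eta_1$-heavy extension of shape $\theta+h$. Suppose that $h+M'\le M$ and $\eta\le p^{-dM}\eta_1\eta'$. Then*
$$p^h(b-b')\in W+p^{h+M'}\mathbb Z_p^d\qquad\text{for all }b,b'\in\Xi_{M',\eta'}(T_1).$$
*In particular, if $h$ is constant or $W=\mathbb Z_p^d$, then $T_1$ is $(M',\eta')$-flat along $W$.*

*Proof.* By (5), the extensions indexed by $b$ and $b'$ have further extensions of shape $\theta+M$ that are $\eta$-heavy for $T$. Take points $\xi,\xi'$ in their caps. Then $\xi-\xi'\in p^\theta(W+p^M\mathbb Z_p^d)$, while $\xi-\xi'\equiv p^{\theta+h}(b-b')$ modulo $p^{\theta+h+M'}$. This gives the first assertion. For constant $h$ we may cancel $p^h$, because $W$ is a direct summand. ∎

**Lemma 4.2 (uncertainty principle).** *Let $T$ be $(M,\eta)$-flat along $W$, with $\eta\le p^{-dM}/100$. Let $C\supset T$ have type $(\sigma-i,\theta)$, where $0\le i\le M$. If $\widetilde C$ is a translate of $C$ in $x$ by an element of $p^{\tau-M}W^\perp$, then $\mu(\widetilde C)\ge\mu(C)/2$.*

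*Proof.* Let $\kappa$ be the cap of $T$, and fix $(t,x)\in\operatorname{box}(T)$. Let $X$ be the class of $x$ modulo $p^{\tau-M}$. It contains the slices of $C$ and $\widetilde C$ at time $t$.

On $X$ write $u_\kappa(t,\cdot)=u_1+u_2$, where $u_1$ is the sum over the caps of the $\eta$-heavy extensions. By Lemma 3.1,
$$\|u_2\|_{\ell^2(X)}^2\le p^{dM}\eta\,\nu(T)\le\nu(C)/100.$$
Any two frequencies of $u_1$ differ by an element of $p^\theta(W+p^M\mathbb Z_p^d)$. Since $\tau+\theta=k$, it follows that $|u_1|$ is invariant under $p^{\tau-M}W^\perp$. The triangle inequality gives $\nu(\widetilde C)^{1/2}\ge0.8\,\nu(C)^{1/2}$. ∎

**Lemma 4.3 (a single heavy extension).** *Let $T$ be a random packet of shape $\theta$, and let $\eta\le p^{-|h|}/100$. Suppose that each value of $T$ has only one $\eta$-heavy extension $T'$ of shape $\theta+h$. Then $T'$ is $\frac12$-heavy, and*
$$\Psi(T)\le\Psi(T')+1+n\log([h]+1).$$

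*Proof.* Decompose $u_\kappa(t,\cdot)=u_1+u_2$ as above, now on the class $X$ of $x$ modulo $p^{\tau-h}$. This time $|u_1|$ is constant on $X$, with $\|u_1\|^2_{\ell^2(X)}=\nu(T')$. Also $\|u_2\|^2_{\ell^2(X)}\le\nu(T)/100$. It follows that $\nu(T)\le2p^{-|h|}\nu(T')$, that is,
$$\mu(T)\le2\,\frac{|\operatorname{box}(T)|}{|\operatorname{box}(T')|}\,\mu(T').$$
The two boxes have a common direction $A\xi$, with $\xi$ in the cap of $T'$. Given $T'$, the packet $T$ is determined by its box. Apply (4) conditionally on $T'$, and then (W3). ∎

## 5. Dilating at small cost

Fix integers $m\ge r\ge1$ and a subgroup $\Gamma$ of $V=(\mathbb Z/p^m)^d$.

A nonempty set $\Xi\subset(\mathbb Z/p^r)^d$ is *$\Gamma$-spanning* if $A(\Xi-\Xi)$ and the reduction of $\Gamma$ together generate a group containing $p^{r-1}(\mathbb Z/p^r)^d$. A law on $V$ is *$\Gamma$-spanning* if its reduction modulo $p^r$ is a convex combination of uniform laws on $\Gamma$-spanning sets. Such laws form a compact convex set.

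Let $(s,y,b)$ be a random element of $\mathbb Z/p^m\times V\times V$, and put $a=y-sAb$. We think of $y$ as the position at time $s$ on the line with data $(a,b)$. Let $s_j,y_j$ be the reductions of $s,y$ modulo $p^j$. For a subgroup $U\subset V$ put
$$\delta_U=\log|U|-H(y\mid s,\ y+U),$$
and define
$$\Phi=\min_{0\le j\le m}\Big[d(m-j)+H(s)-H(s,y\mid s_j,y_j)\Big]-\delta_\Gamma.$$

**Lemma 5.1.** *There is $K=K(p,Q,m)$ such that, whenever the law of $b$ is $\Gamma$-spanning,*
$$\Phi\le dr+1+K\big[I(s;a,b)+I(b;s,y)\big].$$

*Proof.* All terms are continuous functions on a compact set of laws, and there are finitely many choices of $r$ and $\Gamma$. So it suffices to prove $\Phi\le dr$ when both mutual informations vanish. Their sum then has a positive lower bound on the compact set $\{\Phi\ge dr+1\}$, where $\Phi$ is bounded.

Assume that they vanish. For all $s$ and $b$ in their respective supports,
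$$\operatorname{law}(y\mid s)=\operatorname{law}(y\mid s,b)=\operatorname{law}(a\mid b)+sAb.$$
So $\operatorname{law}(y\mid s)$ is the translate of $\operatorname{law}(y\mid s')$ by $(s-s')Ab$, for every such $b$. All these laws are therefore invariant under every element $(s-s')A(b-b')$.

Let $j\le m$ be maximal such that $s_j$ is constant. Let $S$ be the group generated by the elements $A(b-b')$. Some difference $s-s'$ is $p^j$ times a unit, and every subgroup of $V$ is stable under units. Hence each $\operatorname{law}(y\mid s)$ is invariant under $p^jS$.

Since $s_j$ is constant, $y_j$ is a function of $(a,b)$, and so is independent of $s$. Thus $H(s,y\mid s_j,y_j)=H(s)+H(y\mid s,y_j)$, which gives
$$\Phi\le\delta_{p^jV}-\delta_\Gamma.$$

The spanning hypothesis gives $S+\Gamma+p^rV\supset p^{r-1}V$. Iterating this inclusion gives $S+\Gamma\supset p^{r-1}V$.

The quantity $\delta_U$ is the increase in $H(y\mid s)$ when an independent uniform element of $U$ is added to $y$. So $0\le\delta_{U'}-\delta_U\le\log[U':U]$ whenever $U\subset U'$. Using the invariance under $p^jS$, we conclude that
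$$\delta_{p^jV}\le dr+\delta_{p^jS+p^j\Gamma}=dr+\delta_{p^j\Gamma}\le dr+\delta_\Gamma.\qquad∎$$

Now let $(t,x,\xi)$ be a random point. Let $C$, $C^+$ and $C^\dagger$ be its cells of types $(\sigma,\theta)$, $(\sigma+m,\theta)$ and $(\sigma,\theta+m)$. In each value of $C$ choose a base point $(t_0,x_0,\xi_0)$, with $t_0$ and $\xi_0$ obtained by truncating $p$-adic expansions. Define, modulo $p^m$,

$$s=p^{-\sigma}(t-t_0),\qquad b=p^{-\theta}(\xi-\xi_0),\qquad y=p^{-\tau}\big(x-x_0-(t-t_0)A\xi_0\big).$$

Then $a=y-sAb=p^{-\tau}(x-x_0-(t-t_0)A\xi)$. Given $C$, knowing $C^+$ is equivalent to knowing $(s,y)$, and knowing $C^\dagger$ is equivalent to knowing $(a,b)$.

**Lemma 5.2.** *Suppose that $C^+$ is admissible, with positive mass, and that:*

1. *conditionally on each value of $C$, the law of $b$ is $\Gamma$-spanning;*
2. *every translate of $C^+$ in $x$ by an element of $p^\tau\Gamma$ has mass at least $\mu(C^+)/2$.*

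*Then*
$$\Psi(C^+)-\Psi(C)\le dr+2+n\log(m+1)+K\big[I(s;C^\dagger\mid C)+I(b;C^+\mid C)\big].$$

*Proof.* We may condition on $C$. By Lemma 3.1, the cells of type $(\sigma+m,\theta)$ in $C$ with a given value of $s$ have total mass $p^{-m}\mu(C)$. By hypothesis 2, $\mu(C^+)$ is at most $2/|\Gamma|$ times the total mass of its $\Gamma$-orbit. So (4) gives
$$\mathbb E\log\frac{\mu(C^+)}{\mu(C)}\le1-m-\log|\Gamma|-H(y+\Gamma\mid s).$$

For $0\le j\le m$, the pair $(s_j,y_j)$ specifies the intermediate cell of type $(\sigma+j,\theta)$. Use (W2) between $C$ and that cell. Use (W3) and (4) between that cell and $C^+$. This gives
$$\mathbb E\log\frac{\omega(C^+)}{\omega(C)}\le j+n(m-j)+n\log(m+1)-H(s,y\mid s_j,y_j).$$

Add these two bounds and $H(C^+)=H(s)+H(y\mid s)$, and minimize over $j$. The result is $1+n\log(m+1)+\Phi$. Now apply Lemma 5.1. ∎

## 6. Induction on the rank

Let $T$ be a random packet of fixed shape $\theta$, with $\sigma\ge2M$. An *$(M,\eta)$-move* is a random $\eta$-heavy extension $T'$ of $T$ whose shape $\theta'$, possibly random, satisfies $\max_i(\theta'_i-\theta_i)=M$. Its *loss* is
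$$\Psi(T)-\Psi(T'\mid\theta').$$
A move lowers $\sigma$ by an amount between $M$ and $2M$.

**Proposition 6.1.** *The following statement holds for $0\le j\le d$.*

**$P(j)$:** *For every $\gamma>0$ and every sufficiently large $M$, there is $\eta>0$ with the following property. If each value of $T$ is $(M,\eta)$-flat along some subspace of rank $j$, then $T$ has an $(M,\eta)$-move with loss at most $\gamma M$.*

The subspace may depend on the value of $T$. The threshold for $M$ and the number $\eta$ are independent of $k,f,\omega$ and $T$. Below, $o(M)$ is also uniform in these data.

*Proof of Theorem 3.2, assuming Proposition 6.1.* Every packet is flat along $\mathbb Z_p^d$, so $P(d)$ always applies. Take $\gamma=\varepsilon$ and fix a suitable $M$.

The packets of shape $0$ correspond to the points $z\in G$. Give them the law proportional to $|u(z)|^2\omega(z)$. Then $\Psi=\log\sum_z|u(z)|^2\omega(z)$.

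While $\sigma\ge2M$, make a move, and condition on a value of the new shape for which $\Psi$ is at least its average. There are at most $k/M$ moves, so the total loss is at most $\varepsilon k$. Apply (4) to the last packet. ∎

Lemma 4.3 with $h=M$ proves $P(0)$, with moves of shape $\theta+M$.

Call a subspace $W$ *$c$-regular* if $AW+W^\perp\supset p^c\mathbb Z_p^d$, where $c\ge0$ is an integer.

**Lemma 6.2.** *Let $1\le j\le d$ and assume $P(j-1)$. For each fixed $c$, the statement $P(j)$ holds for packets that are flat along $c$-regular subspaces of rank $j$.*

*Proof.* We construct a move with loss at most $8\gamma M$, which suffices.

**Step 1: parameters.** Choose the following in order.

- Take $M'\ge1/\gamma$ and $\eta'\le1$ for which $P(j-1)$ holds with loss $\gamma M'$. Put $r=M'+c$ and $\eta''=p^{-dc}\eta'$.
- Take $m\ge r$ with $dr+2+n\log(m+1)\le\gamma m$. Let $K$ be as in Lemma 5.1.
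- Take a positive integer $L\ge K/\gamma$.
- Take $M$ large. Put $\eta_1=(\eta'')^{2M}$ and $\eta=p^{-2dM}\eta_1\eta''/100$.

Assign to each value of $T$ a $c$-regular subspace $W$ along which it is flat. Let $Y_0$ be the reduction of $W$ modulo $p^m$. It determines its annihilator $\Gamma$, which is the reduction of $W^\perp$.

**Step 2: a chain of extensions.** We construct packets $T_0=T,T_1,\dots$ and records $Y_0,Y_1,\dots$, where $Y_i$ determines the shape $\theta^{(i)}$ of $T_i$. The chain ends when $\max(\theta^{(i)}-\theta)>M-r$.

Before it ends, call $T_i$ *narrow* if it is $(M',\eta')$-flat along some subspace of rank $j-1$, and *broad* otherwise. Append this bit to $Y_i$, obtaining $Y_i^+$. Then choose $T_{i+1}$ as follows.

- If $T_i$ is narrow, apply $P(j-1)$ to the law of $T_i$ conditional on $Y_i^+$.
- If $T_i$ is broad, choose uniformly among its $\eta''$-heavy extensions of shape $\theta^{(i)}+r$. Such extensions exist, by broadness and (5).

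Each choice uses only $T_i$, $Y_i^+$ and fresh randomness. Set $Y_{i+1}=(Y_i^+,\theta^{(i+1)})$.

There are at most $2M$ steps, so every $T_i$ is an $\eta_1$-heavy extension of $T$. Moreover, either $W=\mathbb Z_p^d$ or all the increments $\theta^{(i)}-\theta$ are constant vectors. In case (a) this is automatic. In case (h) with $j=1$ it holds because we use the moves constructed for $P(0)$. So Lemma 4.1 transfers flatness along $W$ to every $T_i$.

We claim that

$$T_i\text{ broad}\quad\Longrightarrow\quad\Xi_{r,\eta''}(T_i)\text{ is }\Gamma\text{-spanning}.\tag{6}$$

By Lemma 4.1, the differences of this set generate a subgroup $S$ of $W/p^rW$. By the elementary divisor theorem, $S$ is generated by $p^{a_1}w_1,\dots,p^{a_j}w_j$ for some basis $w_1,\dots,w_j$ of $W$.

By (5), the reduction of $\Xi_{r,\eta''}(T_i)$ modulo $p^{M'}$ contains $\Xi_{M',\eta'}(T_i)$. If one of the exponents were at least $M'$, then $T_i$ would be narrow. So $S$ contains $p^{M'-1}W$ modulo $p^r$. Since $W$ is $c$-regular and $r-1=M'-1+c$, this proves (6).

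**Step 3: stopping the chain.** We bound the loss in each step, conditionally on the record. Recording a bit costs at most $1$. So a narrow step costs at most $\gamma M'+1\le2\gamma M'$, and there are at most $2M/M'$ narrow steps.

In a broad step,
$$\mu(T_i)\le\mu(T_{i+1})/\eta'',\qquad\omega(T_i)\le p^{2r}\omega(T_{i+1}),$$
and given $T_{i+1}$ there are at most $p^{(d+2)r}$ possibilities for $T_i$. So a broad step costs at most $C_1=1+\log(1/\eta'')+(d+4)r$.

For $1\le l\le L$, let $B_l$ be the event that the chain contains at least $lm$ broad packets. On $B_l$, let $(T^l,Y^l,\theta^l)$ be $(T_i,Y_i^+,\theta^{(i)})$ at the $lm$th broad packet. Off $B_l$, let it be the final packet, record and shape. Summing the conditional bounds over the tree of records gives

$$\Psi(T)-\Psi(T^l\mid Y^l)\le H(Y_0)+4\gamma M+LmC_1=4\gamma M+o(M).\tag{7}$$

Put $M^l=M-\max(\theta^l-\theta)$ and $\sigma^l=k-[\theta^l]$. Then $\sigma^l\ge2M^l$. We will complete the move by dilating $T^l$ by $M^l$ and then lengthening it. The index $l$ is chosen in Step 5.

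**Step 4: dilation.** As a function of the whole chain, choose $(t,x)$ in the box of $T_0$ and $\xi$ in the cap of the final packet. The point $(t,x,\xi)$ lies in every $T_i$. Write $C(\sigma',\theta')$ for its cell of type $(\sigma',\theta')$. We must pass from $T^l=C(\sigma^l,\theta^l)$ to $C(\sigma^l-M^l,\theta^l)$.

Off $B_l$ we have $M^l<r$, so this costs at most $r$ by Lemma 3.3.

On $B_l$, condition on $Y^l$. Divide $[\sigma^l-M^l,\sigma^l]$ into intervals $[\sigma',\sigma'+m]$ with $m\mid\sigma'$, and end pieces of total length at most $2m$. Use Lemma 3.3 on the end pieces. On each full interval use Lemma 5.2, with $C=C(\sigma',\theta^l)$. We check its two hypotheses.

1. Given $Y^l$ and $T^l$, the next extension is chosen uniformly. By (6), $b$ modulo $p^r$ is then uniform on a $\Gamma$-spanning set. Since $C$ is a function of $T^l$, the law of $b$ given $Y^l$ and $C$ is $\Gamma$-spanning.
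2. By Lemma 4.1, $T^l$ is $(M^l,p^{-dM}/100)$-flat along $W$. So Lemma 4.2 gives hypothesis 2.

Let $I_1(l,\sigma')$ and $I_2(l,\sigma')$ be the two mutual informations in Lemma 5.2, averaged over $Y^l$. A value of $Y^l$ for which the interval is not used contributes zero. By the choice of $m$, the dilation costs at most

$$r+2m+\gamma M+K\sum_{\sigma'}\big(I_1(l,\sigma')+I_2(l,\sigma')\big).\tag{8}$$

**Step 5: two applications of the chain rule.** First fix $l$ and a value of $Y^l$. The variable $b$ consists of the $m$ digits of $\xi$ starting at position $\theta^l$, so it does not depend on $\sigma'$. The cells $C(\sigma',\theta^l)$ become finer as $\sigma'$ increases. The terms $I_2$ therefore telescope, and since $H(b)\le dm$,
$$\sum_{\sigma'}I_2(l,\sigma')\le dm.$$

Next fix $\sigma'$. The variable $s$ consists of the $m$ digits of $t$ starting at position $\sigma'$, so it does not depend on $l$. Let $X_l$ be $(Y^l,C(\sigma',\theta^l))$ on $B_l$, and the entire outcome off $B_l$. Let $X_{L+1}$ be the entire outcome.

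On $B_{l+1}$, the record $Y^{l+1}$ determines $Y^l$. Also $\theta^{l+1}\ge\theta^l+m$ there, because $m$ broad steps lie between the two stops. Hence $X_{l+1}$ determines $X_l$, and on $B_l$ it also determines $C(\sigma',\theta^l+m)$. It follows that
$$I_1(l,\sigma')\le H(s\mid X_l)-H(s\mid X_{l+1}),\qquad\text{so}\qquad\sum_{l=1}^LI_1(l,\sigma')\le m.$$

All the intervals used lie in $[\sigma-2M,\sigma]$, so at most $2M/m$ values of $\sigma'$ occur. We can therefore fix $l$ with
$$\sum_{\sigma'}I_1(l,\sigma')\le2M/L.$$
For this $l$, the quantity (8) is at most $3\gamma M+o(M)$.

Finally, apply Lemma 3.4 conditionally on $Y^l$, at a cost of $O(\log M)$. This produces an extension $T'$ of $T$ of shape $\theta'=\theta^l+M^l$, with
$$\nu(T')\ge\tfrac12p^{-dM}\eta_1\nu(T)\ge\eta\nu(T).$$
Since $Y^l$ determines $\theta'$, we have $\Psi(T'\mid\theta')\ge\Psi(T'\mid Y^l)$. Together with (7), the total loss is at most $7\gamma M+o(M)\le8\gamma M$. ∎

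*Proof of Proposition 6.1.*

**Case (a).** Let $w_1,\dots,w_j$ be a basis of a subspace $W$. We have $\mathbb Z_p^d/W^\perp\cong\operatorname{Hom}(W,\mathbb Z_p)$. So the index of $AW+W^\perp$ in $\mathbb Z_p^d$ is $|\det(w_i\cdot Aw_{i'})|_p^{-1}$.

This determinant never vanishes, because an anisotropic form is nondegenerate on every subspace. The set of such bases is compact. Hence there is a single $c$ for which all subspaces are $c$-regular. Lemma 6.2 now gives $P(1),\dots,P(d)$ in turn.

**Case (h).** The full space $\mathbb Z_p^2$ is $0$-regular, so $P(2)$ follows from $P(1)$ by Lemma 6.2. To prove $P(1)$, we must handle lines close to the two null directions.

Up to swapping the coordinates, every subspace of rank one agrees modulo $p^M$ with
$$W=\mathbb Z_p(p^a\upsilon,1),\qquad0\le a\le M,\quad\upsilon\in\mathbb Z_p^\times.$$
Condition on $a$ and on the order of the coordinates, at a cost of at most $\log(2M+2)$. Put $h=(a,0)$, and take $\eta\le p^{-3M}/100$.

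By (5) and flatness, each value of $T$ has only one $(p^{-M}/100)$-heavy extension $T_1$ of shape $\theta+h$. Indeed, the first coordinate of every element of $W$ is divisible by $p^a$. By Lemma 4.3, $T_1$ is $\frac12$-heavy, and passing to it costs $O(\log M)$.

We have $W=p^hW'$ with $W'=\mathbb Z_p(\upsilon,1)$. So Lemma 4.1 shows that $T_1$ is $(M-a,\,2p^{2M}\eta)$-flat along $W'$. The group $AW'+W'^\perp$ is generated by $(1,\upsilon)$ and $(1,-\upsilon)$. It contains $2\mathbb Z_p^2$, so $W'$ is $1$-regular.

Let $M_0$ be the threshold in Lemma 6.2 for $j=c=1$ and the given $\gamma$.

- If $M-a\ge M_0$, that lemma gives a move of length $M-a$ from $T_1$ with loss at most $\gamma M$. This requires only that $\eta$ be small enough for the finitely many values of $a$.
- If $M-a<M_0$, Lemmas 3.3 and 3.4 give such a move with loss $O(M_0)$.

In both cases the final shape is $\theta+(M,M-a)$, and the final packet is $\eta$-heavy for $T$ once $\eta$ is small enough. The total loss is at most $\gamma M+o(M)$. Since $\gamma$ is arbitrary, this proves $P(1)$. ∎

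This completes the proofs of Theorems 3.2, 2 and 3.

## 7. From local to global estimates

We deduce Theorem 1 from (2) by Tao's $\varepsilon$-removal argument [Ta]. Regard $\mathcal Ef$ as a function on the discrete group $\mathbb Q_p^n/\mathbb Z_p^n$, and normalize $\|f\|_{L^{q_0}}=1$. We show that for every nonempty finite set $E$ and every $\delta>0$,

$$\sum_E|\mathcal Ef|^{q_0}\lesssim_\delta|E|^\delta.\tag{9}$$

This suffices. It gives $\#\{|\mathcal Ef|>\alpha\}\lesssim_\delta\alpha^{-q_0/(1-\delta)}$ for $\delta<1$. Since $|\mathcal Ef|\le1$, the $L^q$ bound follows for every $q>q_0$.

**Separated balls.** For $z=(t,x)$ put $e_z(\xi)=\chi(x\cdot\xi-tQ(\xi))$. For $R=p^k$, let $P_R$ denote averaging over cosets of $p^k\mathbb Z_p^d$.

The integral $\int e_z$ vanishes if $|x|>\max(1,|t|)$. Its squared modulus is at most the measure of $\{\eta\in\mathbb Z_p^d:|tA\eta|\le1\}$. Hence $|\int e_z|\lesssim|z|^{-1/2}$. Rescaling each coset gives
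$$\|P_Re_z\|_\infty\le C_0R|z|^{-1/2}$$
for some $C_0\ge1$.

Take at most $|E|$ points $z_j$ at mutual distances at least $(C_0R|E|)^2$. Put $S_jf=P_R(e_{z_j}f)$. For $i\ne j$ we have $\|S_iS_j^*\|_{2\to2}\le1/|E|$. By Schur's test, $\sum_j\|S_jf\|_2^2\le2\|f\|_2^2$. Interpolation with the trivial $L^\infty$ bound gives $\sum_j\|S_jf\|_{q_0}^{q_0}\le2$.

For $|w|\le R$ we have $\mathcal Ef(z_j+w)=\mathcal E(S_jf)(w)$. So (2) gives

$$\sum_j\sum_{B(z_j,R)}|\mathcal Ef|^{q_0}\lesssim_\varepsilon R^\varepsilon.\tag{10}$$

**Covering $E$.** Fix an integer $J$. Let $R_0=1$, and let $R_{i+1}$ be the least power of $p$ exceeding $(C_0R_i|E|)^2$. For each $z\in E$ there is $i<J$ with
$$|E\cap B(z,R_{i+1})|\le|E|^{1/J}\,|E\cap B(z,R_i)|,$$
because the product of these $J$ ratios is at most $|E|$.

Each ball of radius $R_{i+1}$ contains at most $|E|^{1/J}$ balls $B(z,R_i)$ with this property. Distinct balls of radius $R_{i+1}$ are more than $R_{i+1}$ apart. Hence $E$ is covered by at most $J|E|^{1/J}$ families to which (10) applies, each with $R\le R_J\le(C|E|)^{2^{J+1}}$.

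Choosing $J$ large and then $\varepsilon$ small proves (9), and with it Theorem 1. ∎
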